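\documentclass[11pt,a4paper]{article}
\usepackage{geometry}
\usepackage[utf8]{inputenc}
\usepackage{parskip}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S^2}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\inte}{int}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\begin{document}

\title{Almost isometric maps of convex spherical regions\\ and Milnor's problem in cartography}
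\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Every map from a region of the sphere to the plane changes the ratios of distances, and cartography asks how small this change can be made. This is an $L^\infty$ counterpart of the basic question of non-Euclidean elasticity, where the deviation from an isometry is measured by an integral. For small or thin bodies the elastic problem can be described explicitly in terms of curvature \cite{MS,KM}. For regions of finite size exact results are rare, because the optimal map solves a nonconvex minimax problem.

This article has two aims. The main one is to solve a problem posed by Milnor \cite{Milnor} in 1969. We show that among all convex spherical regions of given area, the cap requires the largest distortion. The other is to compute the optimal distortion of a small convex region of arbitrary shape to leading order.

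Let $\Sph$ be the unit sphere, with metric $g$ and geodesic distance $d$, and write $|A|$ for area. If $f$ maps $A\subset\Sph$ to $\R^2$ or to $\Sph$, its \emph{distortion} is
\[
 \delta(f):=\log\frac{\sup_{x\ne x'}\dist(f(x),f(x'))/d(x,x')}{\inf_{x\ne x'}\dist(f(x),f(x'))/d(x,x')} ,
\]
with $\delta(f)=\infty$ unless $f$ is bilipschitz. We set $\delta(A):=\inf\{\delta(f): f\colon A\to\R^2\}$. A \emph{convex region} is an intersection of closed hemispheres which has nonempty interior. It is a \emph{convex body} if it lies in an open hemisphere.

Milnor proved that for a cap $D_\alpha$ of radius $\alpha$ the azimuthal equidistant projection is optimal, so that
\begin{equation}\label{eq:cap}
 \delta(D_\alpha)=\log\frac{\alpha}{\sin\alpha}.
\end{equation}
He asked whether every convex region with the area of $D_\alpha$ admits a map with at most this distortion. He also asked whether the cruder bound $\delta(K)<|K|/4\pi$ holds for every convex region $K$. The classical theory of conformal projections, due to Chebyshev and described in \cite{Milnor}, gives neither bound. Already for a cap of area $a$, the best conformal map has distortion $-\log(1-a/4\pi)>a/4\pi$. The problem was raised again by Petrunin \cite{Petrunin}, who observed that the answer is positive if area is replaced by perimeter. To our knowledge it has remained open.

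Our first result answers both questions affirmatively. If $K$ is a convex region with $|K|=|D_\alpha|$, then there is a map $f\colon K\to\R^2$ such that
\[
 d(x,x')\le|f(x)-f(x')|\le\frac{\alpha}{\sin\alpha}\,d(x,x')\qquad\text{for all }x,x'\in K .
\]
Among convex bodies, the constant can be improved for every set other than the cap, see Theorem~\ref{thm:main}. By the isoperimetric inequality this contains the statement for the perimeter.

Our second result concerns small regions. If $K_h$ is the region whose gnomonic image is $h\Omega$, for a planar convex body $\Omega$, then
\[
 \lim_{h\to0}\frac{\delta(K_h)}{h^2}=\frac1{\Lambda_0(\Omega)},\qquad
 \Lambda_0(\Omega):=\inf\Big\{\int_\Omega\tr(D^2\varphi)_+\,dy:\ \varphi\in C_c^\infty(\inte\Omega),\ \int_\Omega\varphi\,dy=1\Big\},
\]
see Theorem~\ref{thm:small}. Here $X_+$ is the positive part of the symmetric matrix $X$.

The starting point is an idea from the work of Kr\"omer and M\"uller \cite{KM} on geodesic tubes. For an almost isometric map between two curved spaces, the difference of the curvatures acts as a prestrain $\mathcal T$. To leading order the optimal embedding then solves a convex problem, in which one approximates $\mathcal T$ by compatible linear strains. Related linearizations appear in \cite{MS}, and in \cite{KuM} for a fixed body with two nearby metrics. In \cite{KM} the small parameter is the thickness of the tube, and Theorem~\ref{thm:small} is a direct $L^\infty$ analogue.

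Milnor's problem has no small parameter. We create one by lowering the curvature of the target sphere in infinitesimal steps. After rescaling, each step is a vector field on $K\subset\Sph$ which reduces the area and whose strain varies as little as possible. We do not construct this field. We obtain it by duality from a sharp lower bound for
\[
 \int_K\tr(\nabla^2u+ug)_+\,dA,\qquad\text{where } u\ge1\text{ on }\partial K\text{ and }\int_Ku\,dA\le0,
\]
see Theorem~\ref{thm:dual}. The duality is that of limit analysis for plastic plates \cite{Temam}, where isoperimetric bounds go back to Schumann \cite{Schumann}. The planar functional is studied in \cite{ABC}. The lower bound is proved by a level set argument in the tradition of \cite{Talenti,Bandle}, combined with the Gauss--Bonnet theorem.

Two points need care. First, the steps can be iterated only if convexity is preserved to first order. This is achieved by prescribing $u\ge1$, rather than $u=1$, on the boundary. Secondly, the sublevel sets of $u$ may have holes, which enter the Gauss--Bonnet formula with the wrong sign. We fill the holes and absorb the resulting error by a monotonicity property of caps, see Lemma~\ref{lem:functions}(iii).

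We close with a comment on convexity. Since $\delta$ is monotone under inclusion, the bound holds for any subset of an open hemisphere in terms of the area of its convex hull. It fails with the area of the set itself, as fine finite subsets of a cap show. We make no claim about uniqueness or differentiability of optimal maps.

\section{Preliminaries}

\subsection{Gnomonic coordinates}

For a function $u$ and a vector field $v$ on $\Sph$ we set
\[
 Lu:=\nabla^2u+ug,\qquad Ev:=\sym\nabla v^\flat .
\]
For a symmetric $2$-tensor $X$ let $\cof X:=(\tr X)g-X$, and similarly in the plane with $\Id$ in place of $g$. This operation exchanges the two eigenvalues, and $\cof X:Y=X:\cof Y$. For symmetric matrices we write
\[
 [X,Y]:=X_{11}Y_{22}+X_{22}Y_{11}-2X_{12}Y_{12},
\]
which is the Euclidean product $\cof X:Y$. We shall often use that
\begin{equation}\label{eq:test}
 S:X\le c\,\tr X_+\qquad\text{if the eigenvalues of $S$ lie in $[0,c]$.}
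\end{equation}

The gnomonic coordinates with pole $p=e_3$ are given by $x=(y,1)/\varrho$, where $y\in\R^2$ and $\varrho=\sqrt{1+|y|^2}$. They map great circles to lines and convex bodies in the open upper hemisphere to planar convex bodies. We have
\begin{equation}\label{eq:gnomonic}
 g_{ij}=\frac{\delta_{ij}}{\varrho^2}-\frac{y_iy_j}{\varrho^4}=\frac{\partial_i\partial_j\varrho}{\varrho},\qquad
 \det g=\varrho^{-6},\qquad
 \Gamma^l_{ij}=-\frac{\delta^l_i\,\partial_j\varrho+\delta^l_j\,\partial_i\varrho}{\varrho}.
\end{equation}
For a given convex body $K$ we choose the pole in $\inte K$, and we identify $K$ with its image. This is possible because the admissible poles form an open set which contains the circumcentre of $K$, a point of $K$. An \emph{edge} of $K$ is a maximal nondegenerate geodesic segment in $\partial K$. We denote the outer unit normal by $\nu$ for the metric $g$ and by $n$ for the Euclidean metric of the chart.

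The next lemma expresses the classical projective invariance of linear strains, see for example \cite{Izmestiev}.

\begin{lemma}\label{lem:gnomonic}
The following assertions hold.
\begin{enumerate}[(i)]
\item $D^2(\varrho u)=\varrho\,Lu$ and $\sym D(\varrho^2v^\flat)=\varrho^2Ev$.
\item $(\cof X:Lu)\,dA=[\varrho^2X,D^2(\varrho u)]\,dy$ for every symmetric $2$-tensor $X$.
\item $\dv\cof Lu=0$.
\item Let $v$ be continuous, and suppose that on an edge the function $w=g(v,\nu)$ satisfies $w''+w\le0$ in the sense of distributions, with respect to arc length. Then $v\cdot n$, computed in the chart, is concave on that edge.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (i) follows by inserting \eqref{eq:gnomonic}. Assertion (ii) follows from (i), since $\cof X:Y=[X,Y]/\det g$ and $dA=\varrho^{-3}dy$. For (iii), note that $\cof Lu=(\Delta u+u)g-\nabla^2u$ and that $\dv\nabla^2u=d\Delta u+du$ on $\Sph$.

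Along an edge, $\nu$ is a constant vector in $\R^3$, and $\varrho\,\nu\cdot x=\nu\cdot(y,1)=c\,n\cdot y+c'$ with constants $c>0$ and $c'$. Differentiate in the direction $v$ at a point of the edge, where $\nu\cdot x=0$. This gives $c\,v\cdot n=\varrho w$. By the first identity in (i), the second derivative of $\varrho w$ along the edge in the chart is a smooth positive multiple of $w''+w$. This proves (iv).
\end{proof}

\subsection{Construction of strain fields}

\begin{lemma}\label{lem:HB}
Let $K$ be a convex body in $\Sph$ or in $\R^2$. Let $A$ be a linear map from a vector space $\mathcal X$ to the symmetric $2$-tensor fields of class $L^1$ on $K$. Let $q\colon\mathcal X\to\R$ be concave and positively homogeneous, with $q(u)\le\int_K\tr(Au)_+$ for all $u$. Then there is a measurable symmetric tensor field $S$ with eigenvalues in $[0,1]$ such that $q(u)\le\int_KS:Au$ for all $u\in\mathcal X$.
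\end{lemma}

\begin{proof}
The functional $N(Y):=\int_K\tr Y_+$ is sublinear on $L^1$. Set
\[
 N'(Y):=\inf_{u\in\mathcal X}\big(N(Y+Au)-q(u)\big).
\]
Then $-N(-Y)\le N'(Y)\le N(Y)$, and $N'$ is sublinear. By the Hahn--Banach theorem there is a linear functional below $N'$. Since it lies below $N$, it has the form $Y\mapsto\int_KS:Y$ with the eigenvalues of $S$ in $[0,1]$. Finally, $-\int_KS:Au\le N'(-Au)\le-q(u)$.
\end{proof}

\begin{lemma}\label{lem:strain}
Let $\Omega\subset\R^2$ be a convex body and let $G_\pm$ be continuous symmetric matrix fields on $\Omega$. Let $e$ be a measurable symmetric matrix field with $G_-\le e\le G_+$ and
\begin{equation}\label{eq:compat}
 \int_\Omega[e,D^2\varphi]\,dy=0\qquad\text{for all }\varphi\in C^\infty_c(\inte\Omega).
\end{equation}
Then $e=\sym D\xi$ for some $\xi\in W^{1,4}(\inte\Omega)\subset C^0(\Omega)$. Moreover, there are fields $\xi_j$, each smooth in a neighbourhood of $\Omega$, and numbers $\eta_j\to0$ such that $\xi_j\to\xi$ uniformly on $\Omega$ and
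\[
 G_--\eta_j\Id\le\sym D\xi_j\le G_++\eta_j\Id\qquad\text{on }\Omega .
\]
\end{lemma}

\begin{proof}
We may assume that $0\in\inte\Omega$. Let $e_j$ be the convolution of $y\mapsto e((1-1/j)y)$ with a nonnegative mollifier of radius $o(1/j)$. For large $j$, the field $e_j$ is smooth in a convex neighbourhood of $\Omega$. By \eqref{eq:compat} it satisfies the Saint-Venant condition
\[
 \partial_2^2(e_j)_{11}+\partial_1^2(e_j)_{22}-2\partial_1\partial_2(e_j)_{12}=0
\]
there. Hence $e_j=\sym D\xi_j$ with $\xi_j$ smooth. The bounds follow from the uniform continuity of $G_\pm$. Since $e_j\to e$ in $L^4(\Omega)$, Korn's inequality shows that $\xi_j$ converges in $W^{1,4}$, after addition of infinitesimal rigid motions. The convergence is uniform by the Sobolev embedding.
\end{proof}

\subsection{Estimates for the convex hull}

For a compact subset $A$ of an open hemisphere, $\conv A$ denotes its spherical convex hull. In gnomonic coordinates this is the usual convex hull.

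\begin{lemma}\label{lem:hull}
Let $K\subset\Sph$ be a convex body and let $v$ be a continuous vector field on $K$ such that $v\cdot n$ is concave on every edge. For a continuous vector field $v'$ on $K$ let
\[
 K_t:=\conv\{y+tv'(y):y\in K\}
\]
in the chart. Then, with a constant $C$ which depends only on $K$ and the chart,
\[
 \limsup_{t\downarrow0}\frac{|K_t|-|K|}t\le\int_{\partial K}g(v,\nu)\,ds+C\sup_K|v'-v| .
\]
\end{lemma}

\begin{proof}
Let $R(\theta)$ and $R_t(\theta)$ be the radial functions of $K$ and $K_t$ in the direction $e_\theta$. Then $|R_t-R|\le Ct\sup|v'|$ for small $t$. Put $\eta:=\sup|v'-v|$. Fix $\theta$, let $y=R(\theta)e_\theta$, and let $n$ be an outer unit normal at $y$. We claim that
\begin{equation}\label{eq:radial}
 \limsup_{t\downarrow0}\frac{R_t(\theta)-R(\theta)}t\le\frac{v(y)\cdot n+\eta}{e_\theta\cdot n}.
\end{equation}
By Carath\'eodory's theorem, $R_t(\theta)e_\theta=\sum_{i=1}^3\lambda_i^t(y_i^t+tv'(y_i^t))$ with convex weights $\lambda_i^t$ and points $y_i^t\in K$. Since $y_i^t\cdot n\le y\cdot n$, we get
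\[
 \frac{R_t(\theta)-R(\theta)}t\;e_\theta\cdot n\le\sum_i\lambda_i^t\,v(y_i^t)\cdot n+\eta .
\]
Along a sequence which realizes the limit superior we may assume that $\lambda_i^t\to\lambda_i$ and $y_i^t\to y_i$. Then $\sum_i\lambda_iy_i=y$. Thus every $y_i$ with $\lambda_i>0$ lies in the face of $K$ with normal $n$. This face is either $\{y\}$ or an edge. In both cases $\sum_i\lambda_iv(y_i)\cdot n\le v(y)\cdot n$, which proves \eqref{eq:radial}.

Now $|K_t|=\int_0^{2\pi}\int_0^{R_t(\theta)}\varrho^{-3}r\,dr\,d\theta$, and the Euclidean length element of $\partial K$ is $dl=R\,d\theta/(e_\theta\cdot n)$. By Fatou's lemma the limit superior in the assertion is at most $\int_{\partial K}\varrho^{-3}(v\cdot n+\eta)\,dl$. Finally, $\varrho^{-3}\,v\cdot n\,dl=g(v,\nu)\,ds$.
\end{proof}

The following observation is familiar from the proof of Kirszbraun's theorem on the sphere \cite{Valentine}.

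\begin{lemma}\label{lem:caps}
If a compact set $K$ lies in a closed cap of radius $\rho<\pi/2$ and $F\colon K\to\Sph$ is $1$-Lipschitz, then $F(K)$ lies in a closed cap of radius $\rho$.
\end{lemma}

\begin{proof}
We have $F(x)\cdot F(x')\ge x\cdot x'$ in $\R^3$. For convex weights $\lambda_i$ this gives
\[
 \Big|\sum_i\lambda_iF(x_i)\Big|\ge\Big|\sum_i\lambda_ix_i\Big|\ge\cos\rho .
\]
Let $z$ be the point closest to the origin in the convex hull of $F(K)$ in $\R^3$. Then $F(x)\cdot z/|z|\ge|z|\ge\cos\rho$ for all $x\in K$.
\end{proof}

\subsection{Setup}

For $m\in(0,2\pi]$ let $r=r(m)\in(0,\pi/2]$ be the radius of the cap of area $m$, so that $m=2\pi(1-\cos r)$. Define
\[
 V(m):=\log\frac r{\sin r},\qquad k(m):=r\cot r,\qquad W(m):=2\pi r\sin r,\qquad H(m):=\frac{W(m)}{1-k(m)},
\]
and set $V(0)=W(0)=0$, $k(0)=1$. The proof of the next lemma is a computation, which we give in Appendix~\ref{se:caps}.

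\begin{lemma}\label{lem:functions}
On $(0,2\pi]$ the following assertions hold.
\begin{enumerate}[(i)]
\item $V'=1/H$, $\ W'=1+k$, and $-k'\ge1/(3\pi)$.
\item $(1-k(m))(2\pi-m)-k'(m)\,m(4\pi-m)=W(m)$.
\item The function $m\mapsto H(m)+m$ is strictly decreasing, and $H(m)\to6\pi$ as $m\to0$. In particular $H$ is strictly decreasing and $V$ is convex.
\end{enumerate}
\end{lemma}

\begin{definition}
For a convex body $K\subset\Sph$ and $u\in C^\infty(\Sph)$ we set
\[
 \mathcal I(u):=\int_K\tr(Lu)_+\,dA,\qquad
 \Lambda(K):=\inf\Big\{\mathcal I(u):\ u\ge1\text{ on }\partial K,\ \int_Ku\,dA\le0\Big\}.
\]
\end{definition}

\section{Main theorem}

\begin{theorem}\label{thm:main}
Let $K\subset\Sph$ be a convex region of area $a=2\pi(1-\cos\alpha)$, where $0<\alpha\le\pi/2$. Then the following statements hold.
\begin{enumerate}[(i)]
\item Sharp bound: there is a map $f\colon K\to\R^2$ with
\[
 d(x,x')\le|f(x)-f(x')|\le\frac\alpha{\sin\alpha}\,d(x,x')\qquad\text{for all }x,x'\in K.
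\]
In particular, $\delta(K)\le V(a)=\delta(D_\alpha)$.
\item Equality: if $K$ is a convex body and not a cap, then $\delta(K)<V(a)$.
\item Normalized area: $\delta(K)\le2\log(\pi/2)\,\dfrac a{4\pi}<\dfrac a{4\pi}$.
\end{enumerate}
\end{theorem}

The geometric input is the following inequality. Its proof is independent of the rest of this section and is given in Section~\ref{se:dual}.

\begin{theorem}\label{thm:dual}
Every convex body $K\subset\Sph$ satisfies $\Lambda(K)\ge H(|K|)$. The inequality is strict if $K$ is not a cap.
\end{theorem}

We begin with the linear problem. The model for the next result is the cap $D_\alpha$ with the field $v=-r\partial_r/(1-\alpha\cot\alpha)$, where $r$ is the distance from the centre.

\begin{proposition}\label{prop:linear}
Let $K\subset\Sph$ be a convex body. There are a number $M\ge0$ and a vector field $v\in W^{1,4}(\inte K)\subset C^0(K)$ with the following properties.
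\begin{enumerate}[(i)]
\item $-(M+1)g\le Ev\le-Mg$ almost everywhere.
\item $\int_{\partial K}g(v,\nu)\,ds=-\Lambda(K)$.
\item In the chart, $v\cdot n$ is concave on every edge.
\item The field $v$ is the uniform limit of fields $v_j$ which are smooth near $K$ and satisfy $-(M+1+\eta_j)g\le Ev_j\le-(M-\eta_j)g$ on $K$, where $\eta_j\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\Lambda=\Lambda(K)$. The functional $u\mapsto\mathcal I(u)-\Lambda\min_{\partial K}u$ is sublinear on $C^\infty(\Sph)$. It is nonnegative whenever $\int_Ku\le0$. This is trivial if $\min_{\partial K}u\le0$, and otherwise it follows from the definition of $\Lambda$ by scaling. The constraint $\int_Ku\le0$ holds strictly for $u=-1$. Hence the Lagrange multiplier theorem for convex problems gives $M\ge0$ such that
\[
 \mathcal I(u)+2M\int_Ku\,dA\ge\Lambda\min_{\partial K}u\qquad\text{for all }u\in C^\infty(\Sph).
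\]
By Lemma~\ref{lem:HB} there is a tensor field $S$ with $0\le S\le g$ and
\begin{equation}\label{eq:ell}
 \ell(u):=\int_K(S:Lu+2Mu)\,dA\ge\Lambda\min_{\partial K}u\qquad\text{for all }u\in C^\infty(\Sph).
\end{equation}
Applying this to $\pm u$, we see that $\ell(1)=\Lambda$, and that $\ell(u)=0$ if $u$ vanishes on $\partial K$.

Define $\eps:=-\cof S-Mg$. Then $-(M+1)g\le\eps\le-Mg$. Since $\cof\eps=-S-Mg$ and $\tr Lu=\Delta u+2u$, we have
\begin{equation}\label{eq:weak}
 \int_K\cof\eps:Lu\,dA=-\ell(u)-M\int_{\partial K}\partial_\nu u\,ds .
\end{equation}
The right hand side vanishes for $u\in C_c^\infty(\inte K)$. By Lemma~\ref{lem:gnomonic}(ii), the matrix field $e=\varrho^2\eps$ therefore satisfies \eqref{eq:compat}. Let $\xi$ and $\xi_j$ be given by Lemma~\ref{lem:strain}, and set $v^\flat=\varrho^{-2}\xi$ and $v_j^\flat=\varrho^{-2}\xi_j$. By Lemma~\ref{lem:gnomonic}(i) we have $Ev=\eps$, and assertions (i) and (iv) hold. Taking $u=1$ in \eqref{eq:weak} gives $\int_K\dv v\,dA=-\Lambda$, which is (ii).

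To prove (iii), introduce Fermi coordinates $(x_1,x_2)$ along an edge, so that the edge lies in $\{x_2=0\}$. Let $u=\chi(x_1)\zeta(x_2)$, where $\chi\ge0$ is smooth and has compact support in the interior of the edge, and $\zeta$ is a cutoff function equal to $1$ near $0$. If the support of $\zeta$ is small, then the support of $u$ meets $\partial K$ only in the edge. Thus $u\ge0$ and $\partial_\nu u=0$ on $\partial K$. With $\tau$ the unit tangent, we have on the edge
\[
 \cof Lu(\nu,\nu)=Lu(\tau,\tau)=\chi''+\chi,\qquad\cof Lu(\nu,\tau)=-Lu(\nu,\tau)=0 .
\]
We integrate by parts, using Lemma~\ref{lem:gnomonic}(iii), and then apply \eqref{eq:weak} and \eqref{eq:ell}. This gives
\[
 \int(\chi''+\chi)\,g(v,\nu)\,dx_1=\int_K\cof Lu:Ev\,dA=-\ell(u)\le0 .
\]
Now (iii) follows from Lemma~\ref{lem:gnomonic}(iv).
\end{proof}

Next we pass from the linear problem to a small finite deformation.

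\begin{proposition}\label{prop:step}
Let $K\subset\Sph$ be a convex body of area $a$, and let $\sigma>H(a)/\Lambda(K)$. Then there is a $1$-Lipschitz map $\Phi\colon K\to\Sph$ such that $b:=|\conv\Phi(K)|$ satisfies
\[
 b<a\qquad\text{and}\qquad\delta(\Phi)\le\sigma\,\big(V(a)-V(b)\big).
\]
\end{proposition}

\begin{proof}
Let $M$, $v$ and $v_j$ be as in Proposition~\ref{prop:linear}, let $p$ be the pole of the chart, and let $\eta>0$. The field $\nabla(p\cdot x)$ has strain $-(p\cdot x)g$, and $p\cdot x$ is bounded below on $K$ by a positive constant. Thus, for large $j$, the smooth field $v':=v_j+\eta\nabla(p\cdot x)$ satisfies $\sup_K|v'-v|\le C\eta$ and
\[
 -(M+1+2\eta)g<Ev'<-Mg\qquad\text{on }K.
\]
By continuity, the strict inequalities persist on the closure of a bounded convex open neighbourhood $U$ of $K$ in the chart.

Set $\Phi_t(y):=y+tv'(y)$. For small $t>0$ this is a diffeomorphism from $U$ onto an open set which contains $\conv\Phi_t(K)$. Moreover $\Phi_t^*g=g+2t\,Ev'+O(t^2)$, and hence
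\[
 e^{-2t(M+1+2\eta)}g\le\Phi_t^*g\le e^{-2tM}g\qquad\text{on }U .
\]
Let $x,x'\in K$. The shortest geodesic from $x$ to $x'$ lies in $K$. The shortest geodesic from $\Phi_t(x)$ to $\Phi_t(x')$ lies in $\conv\Phi_t(K)$, so it is the image of a curve in $U$ from $x$ to $x'$. Therefore
\[
 e^{-t(M+1+2\eta)}d(x,x')\le d(\Phi_t(x),\Phi_t(x'))\le e^{-tM}d(x,x').
\]
Thus $\Phi_t$ is $1$-Lipschitz on $K$, and its distortion there is at most $t(1+2\eta)$.

Let $b_t:=|\conv\Phi_t(K)|$. Then $b_t\to a$ as $t\to0$. Lemma~\ref{lem:hull}, Proposition~\ref{prop:linear}(ii),(iii) and the identity $V'=1/H$ give
\[
 \liminf_{t\downarrow0}\frac{V(a)-V(b_t)}t\ge\frac{\Lambda(K)-C\eta}{H(a)},
\]
with $C$ independent of $\eta$. Choose $\eta$ so small that $\sigma(\Lambda(K)-C\eta)>(1+2\eta)H(a)$. Then $\Phi=\Phi_t|_K$ has the required properties for small $t$.
\end{proof}

The admissible size of $t$ depends on $K$ in an uncontrolled way. We therefore replace the iteration of Proposition~\ref{prop:step} by a minimality argument. We use repeatedly that $\delta(f\circ\Phi)\le\delta(f)+\delta(\Phi)$.

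\begin{proof}[Proof of Theorem~\ref{thm:main}]
\begin{step}[Shrinking a convex body to a point]
Let $K$ be a convex body and fix $\sigma>1$. For a $1$-Lipschitz map $F\colon K\to\Sph$ set $b(F):=|\conv F(K)|$, which is well defined by Lemma~\ref{lem:caps}. Let $\mathcal F$ be the set of those $1$-Lipschitz maps for which
\begin{equation}\label{eq:class}
 \delta(F)\le\sigma\big(V(a)-V(b(F))\big).
\end{equation}
The inclusion of $K$ belongs to $\mathcal F$. For $F\in\mathcal F$ let $l(F):=\inf_{x\ne x'}d(F(x),F(x'))/d(x,x')$. Then
\begin{equation}\label{eq:scale}
 l(F)^2a\le|F(K)|\le b(F),\qquad\operatorname{diam}F(K)\le\pi e^{\sigma V(a)}\,l(F).
\end{equation}
We claim that $b_*:=\inf_{\mathcal F}b(F)=0$.

Suppose that $b_*>0$, and let $F_j$ be a minimizing sequence. By the Arzel\`a--Ascoli theorem we may assume that $F_j$ converges uniformly to a $1$-Lipschitz map $F$. By Lemma~\ref{lem:caps}, for large $j$ all images lie in a compact subset of one open hemisphere. Hence the convex hulls converge and $b(F)=b_*$. Since $b(F_j)\ge b_*$, the second inequality in \eqref{eq:scale} shows that $l(F_j)$ stays away from zero. The upper and lower Lipschitz bounds thus pass to the limit, and $F\in\mathcal F$.

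The set $K':=\conv F(K)$ is a convex body of area $b_*$. By Theorem~\ref{thm:dual} we have $\sigma>H(b_*)/\Lambda(K')$. Let $\Phi$ be the map of Proposition~\ref{prop:step} for $K'$, and let $b':=|\conv\Phi(K')|<b_*$. Then $\Phi\circ F$ is $1$-Lipschitz, $b(\Phi\circ F)\le b'$, and
\[
 \delta(\Phi\circ F)\le\sigma\big(V(b_*)-V(b')\big)+\sigma\big(V(a)-V(b_*)\big)\le\sigma\big(V(a)-V(b(\Phi\circ F))\big).
\]
Thus $\Phi\circ F\in\mathcal F$, which contradicts the definition of $b_*$.
\end{step}

\begin{step}[The bound for convex bodies]
Choose $F_j\in\mathcal F$ with $b(F_j)\to0$. By \eqref{eq:scale}, the diameter of $F_j(K)$ tends to zero. Let $\pi_j$ be a gnomonic projection with pole in $F_j(K)$. By \eqref{eq:gnomonic}, the distortion of $\pi_j$ on $F_j(K)$ tends to zero. Hence
\[
 \delta(K)\le\liminf_{j\to\infty}\delta(\pi_j\circ F_j)\le\sigma V(a).
\]
Letting $\sigma\downarrow1$, we obtain $\delta(K)\le V(|K|)$ for every convex body $K$.
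\end{step}

\begin{step}[Proof of (i)]
Let $K$ be a convex region. Its interior is a convex subset of an open hemisphere, and is therefore the union of an increasing sequence of convex bodies $K_j$. Fix $x_0\in K_1$. By Step~2, and after a dilation and a translation of the plane, there are maps $f_j\colon K_j\to\R^2$ with $f_j(x_0)=0$ and
\[
 d(x,x')\le|f_j(x)-f_j(x')|\le e^{V(a)+1/j}\,d(x,x')\qquad\text{for }x,x'\in K_j .
\]
A subsequence converges pointwise on $\inte K$. The limit extends by continuity to $K=\overline{\inte K}$ and satisfies the inequalities in (i). The identity $V(a)=\delta(D_\alpha)$ is Milnor's theorem \eqref{eq:cap}.
\end{step}

\begin{step}[Proof of (ii) and (iii)]
If $K$ is a convex body and not a cap, then $\Lambda(K)>H(a)$ by Theorem~\ref{thm:dual}. Thus Proposition~\ref{prop:step} applies with some $\sigma<1$. Using Step~2 for $\conv\Phi(K)$, we get
\[
 \delta(K)\le\delta(\Phi)+V(b)\le\sigma\big(V(a)-V(b)\big)+V(b)<V(a).
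\]
Finally, $V$ is convex and $V(0)=0$. Hence $V(a)\le\frac a{2\pi}V(2\pi)=\frac a{2\pi}\log\frac\pi2$. Since $2\log(\pi/2)<0.91$, assertion (iii) follows from (i).\qedhere
\end{step}
\end{proof}

\section{Convergence of the distortion for small regions}

In this section we use the rigidity estimate of Friesecke, James and M\"uller \cite[Thm.~3.1]{FJM}. It states that on a bounded Lipschitz domain in $\R^2$, every $f\in W^{1,2}$ admits a rotation $Q$ with $\|Df-Q\|_{L^2}\le C\|\dist(Df,SO(2))\|_{L^2}$, where $C$ depends only on the domain.

\begin{theorem}\label{thm:small}
Let $\Omega\subset\R^2$ be a convex body and let $K_h\subset\Sph$ be the set with gnomonic image $h\Omega$. Then
\[
 \lim_{h\to0}\frac{\delta(K_h)}{h^2}=\frac1{\Lambda_0(\Omega)}\le\frac{|\Omega|}{6\pi},
\]
where $\Lambda_0(\Omega)$ is defined in the introduction.
\end{theorem}

\begin{proof}
Write $\Lambda_0=\Lambda_0(\Omega)$. For compactly supported $\varphi$ we have $\int\Delta\varphi=0$, so $2\int\tr(D^2\varphi)_+$ is the integral of the trace norm of $D^2\varphi$. Hence $\Lambda_0>0$ by the Poincar\'e inequality. By \eqref{eq:gnomonic}, a dilation of $K_h$ is isometric to $\Omega$ with a metric $g_h$ whose geodesics are straight lines and which satisfies
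\[
 g_h=\Id+2h^2\mathcal T+O(h^4),\qquad\mathcal T(y):=-\tfrac12\big(|y|^2\Id+y\otimes y\big).
\]
Integration by parts gives
\begin{equation}\label{eq:prestrain}
 \int_\Omega[\mathcal T,D^2\varphi]\,dy=-\int_\Omega\varphi\,dy\qquad\text{for }\varphi\in C_c^\infty(\inte\Omega).
\end{equation}

Upper bound: We apply Lemma~\ref{lem:HB} with $A\varphi=D^2\varphi$ and the linear functional $q(\varphi)=\Lambda_0\int\varphi$. This gives $S$ with $0\le S\le\Id$ and $\int S:D^2\varphi=\Lambda_0\int\varphi$ for all $\varphi\in C_c^\infty(\inte\Omega)$. By \eqref{eq:prestrain}, the field $e:=\mathcal T+\Lambda_0^{-1}\cof S$ satisfies \eqref{eq:compat}, and $\mathcal T\le e\le\mathcal T+\Lambda_0^{-1}\Id$. Let $\xi_j$ be as in Lemma~\ref{lem:strain}, and set $f(y):=y+h^2\xi_j(y)$. For $y\ne y'$ and $\tau=(y'-y)/|y'-y|$ we have
\[
 \frac{|f(y)-f(y')|}{d_{g_h}(y,y')}=1+h^2\int_0^1\tau\cdot(\sym D\xi_j-\mathcal T)\big(y+t(y'-y)\big)\tau\,dt+O(h^4),
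\]
uniformly in $y,y'$ for fixed $j$. Hence $\limsup_{h\to0}h^{-2}\delta(K_h)\le\Lambda_0^{-1}+2\eta_j$, and we let $j\to\infty$.

Lower bound: Let $m_h:=h^{-2}\delta(K_h)+h^2$, which is bounded as $h\to0$. Choose $f_h\colon\Omega\to\R^2$ with $d_{g_h}(y,y')\le|f_h(y)-f_h(y')|\le e^{h^2m_h}d_{g_h}(y,y')$. Then
\[
 g_h\le Df_h^TDf_h\le e^{2h^2m_h}g_h\qquad\text{almost everywhere.}
\]
The Jacobian of a bilipschitz map of a connected open set has constant sign almost everywhere. After a reflection we may therefore assume that $\dist(Df_h,SO(2))\le Ch^2$. By the rigidity estimate, after a rotation, $Df_h=\Id+h^2Dw_h$ with $Dw_h$ bounded in $L^2$. Consequently
\[
 X_h:=\frac{Df_h^TDf_h-g_h}{2h^2}=\sym Dw_h-\mathcal T+R_h,\qquad\|R_h\|_{L^1}\le Ch^2,
\]
and $0\le X_h\le(m_h+Ch^2)\Id$. Let $\varphi\in C_c^\infty(\inte\Omega)$ with $\int\varphi=1$. Since $\int[\sym Dw_h,D^2\varphi]=0$, it follows from \eqref{eq:prestrain} and \eqref{eq:test} that
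\[
 1+O(h^2)=\int_\Omega[X_h,D^2\varphi]\,dy\le(m_h+Ch^2)\int_\Omega\tr(D^2\varphi)_+\,dy .
\]
Letting $h\to0$ and minimizing over $\varphi$, we get $\liminf_{h\to0}m_h\ge\Lambda_0^{-1}$.

The inequality in the assertion follows from Theorem~\ref{thm:main}, since $V'(0+)=1/6\pi$ and $|K_h|=h^2|\Omega|+O(h^4)$.
\end{proof}

\begin{remark}
In plasticity, $2\Lambda_0(\Omega)$ is the collapse load of a uniformly loaded clamped plate with the square yield criterion and unit yield moment. For the unit square Fox \cite{Fox} found the value $42.851$. With this value, the optimal distortion of a small square of area $a$ is about $0.0467\,a$. For a cap it is about $0.0531\,a$.
\end{remark}

\section{Minimization of the dual functional}\label{se:dual}

We now prove Theorem~\ref{thm:dual}. We use the spherical isoperimetric inequality, see for example \cite{Osserman}. It states that a set of area $m$ and perimeter $P$ satisfies $P^2\ge m(4\pi-m)$. For a convex body, equality holds only if it is a cap.

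\begin{proof}[Proof of Theorem~\ref{thm:dual}]
\setcounter{step}{0}
Let $a=|K|<2\pi$. We call $u\in C^\infty(\Sph)$ \emph{generic} if it is a Morse function, $0$ and $1$ are regular values, $u>1$ on $\partial K$, and $\int_Ku\,dA<0$. Every competitor in the definition of $\Lambda(K)$ is a $C^2$ limit of generic functions: replace $u$ by $(1+2\eta)u-\eta$ and perturb. It therefore suffices to estimate $\mathcal I(u)$ for generic $u$. Set $s_0:=\min_Ku<0$.

\begin{step}[Filled sublevel sets]
For a regular value $s\in(s_0,1]$, the set $K\cap\{u=s\}$ consists of finitely many disjoint smooth closed curves in $\inte K$. Each bounds an open disc in $K$. Let $F_s$ be the union of these discs. Then $F_s$ is a nonempty disjoint union of discs, bounded by the outermost curves. It contains $K\cap\{u<s\}$, and $\nabla u$ points out of $F_s$ on $\partial F_s$. For regular values $s<s'$ we have $\overline{F_s}\subset F_{s'}$. For a critical value $s$ we define $F_s$ as the union of the sets $F_{s'}$ with regular $s'<s$.

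On an interval of regular values the level curves move by an isotopy. Hence $\mu(s):=|F_s|$ is smooth there, with
\[
 \mu'(s)=\int_{\partial F_s}\frac1{|\nabla u|}\,d\mathcal H^1 .
\]
On $[s_0,1]$ the function $\mu$ is increasing and left continuous. The measure $d\mu$ is the sum of $\mu'\,ds$ and finitely many atoms at critical values.

For $x\in F_1$ let $\tilde u(x):=\inf\{s:x\in F_s\}$. Then
\[
 \{\tilde u<s\}=F_s,\qquad\tilde u\le u\ \text{ on }F_1,\qquad\tilde u=s\ \text{ on }\partial F_s\ \text{ for regular }s<1 .
\]
In particular, $\tilde u$ pushes the area measure of $F_1$ forward to $d\mu$.

Let $J(s):=\int_{F_s}\Delta u\,dA$. For regular $s$ we have $J(s)=\int_{\partial F_s}|\nabla u|\,d\mathcal H^1$. By left continuity, $J(s)\ge0$ for all $s$. For regular $s$ let $P(s)$ be the length of $\partial F_s$, and let
\[
 D(s):=P(s)^2-\mu(s)(4\pi-\mu(s))\ge0
\]
be the isoperimetric deficit. The Cauchy--Schwarz inequality gives
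\begin{equation}\label{eq:CS}
 J(s)\mu'(s)\ge P(s)^2=\mu(s)(4\pi-\mu(s))+D(s).
\end{equation}
If $\tau$ is the unit tangent and $\kappa$ the geodesic curvature of $\partial F_s$, then $\nabla^2u(\tau,\tau)=\kappa|\nabla u|$. Since $F_s$ consists of at least one disc, the Gauss--Bonnet theorem yields
\begin{equation}\label{eq:GB}
 \int_{\partial F_s}\frac{Lu(\tau,\tau)}{|\nabla u|}\,d\mathcal H^1\ge2\pi-\mu(s)+s\mu'(s).
\end{equation}
\end{step}

\begin{step}[The test tensor]
We remove from $\mu$ the jumps at positive levels, and set
\[
 \hat\mu(s):=\mu(s)-\sum_{0<s'<s}\big(\mu(s'+)-\mu(s')\big),\qquad a_0:=\hat\mu(1),\qquad a_1:=\mu(1).
\]
Then $0<a_0\le a_1\le a$ and $\hat\mu'=\mu'$ almost everywhere. All jumps of $\hat\mu$ occur at negative levels, and
\begin{equation}\label{eq:muhat}
 \mu-\hat\mu=0\ \text{ on }[s_0,0],\qquad0\le\mu-\hat\mu\le a_1-a_0\ \text{ on }[0,1].
\end{equation}
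Let $c:=k(a_0)\in(0,1)$, and define
\[
 \beta:=k(\hat\mu(\tilde u+))-c\ \text{ on }F_1,\qquad\beta:=0\ \text{ on }K\setminus F_1 ,
\]
where $\hat\mu(s+)$ is the limit from the right. Since $k$ is decreasing, $0\le\beta\le1-c$. In terms of the nonnegative measure $\omega:=-d(k\circ\hat\mu)$ on $[s_0,1)$ we have
\begin{equation}\label{eq:layer}
 \beta=\int_{[s_0,1)}\mathbf 1_{F_s}\,d\omega(s).
\end{equation}

Let $O$ be the union of the curves $\partial F_s$ over all regular $s\in(s_0,1)$. This is an open set. The tensor field $\beta g+\mathbf 1_O(1-c-\beta)\,\tau\otimes\tau$ has eigenvalues in $[0,1-c]$. By \eqref{eq:test}, and since $\int_Ku<0$,
\begin{equation}\label{eq:three}
 (1-c)\,\mathcal I(u)\ge\int_K\beta\,\Delta u\,dA+\int_O(1-c-\beta)Lu(\tau,\tau)\,dA+2\int_K(\beta+c)u\,dA .
\end{equation}
\end{step}

\begin{step}[Estimate of the three terms]
For the first term we use \eqref{eq:layer} and drop the atoms of $\omega$, which is allowed because $J\ge0$. We then apply \eqref{eq:CS}, the bound $-k'\ge1/(3\pi)$, and the monotonicity of $m(4\pi-m)$ on $[0,2\pi]$. This gives
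\begin{align}
 \int_K\beta\,\Delta u\,dA&=\int_{[s_0,1)}J\,d\omega\ge\int_{s_0}^1-k'(\hat\mu)\,\mu'J\,ds\notag\\
 &\ge\int_{s_0}^1-k'(\hat\mu)\,\hat\mu(4\pi-\hat\mu)\,ds+\frac1{3\pi}\int_{s_0}^1D\,ds .\label{eq:first}
\end{align}

On $\partial F_s$ we have $1-c-\beta=1-k(\hat\mu(s))\in[0,1-c]$. By the coarea formula, \eqref{eq:GB} and \eqref{eq:muhat},
\begin{align}
 \int_O(1-c-\beta)Lu(\tau,\tau)\,dA\ge{}&\int_{s_0}^1(1-k(\hat\mu))(2\pi-\hat\mu)\,ds-(1-c)(a_1-a_0)\notag\\
 &+\int_{s_0}^1(1-k(\hat\mu))\,s\,\hat\mu'\,ds .\label{eq:second}
\end{align}

For the third term, note that $u\ge1$ on $K\setminus F_1$ and $u\ge\tilde u$ on $F_1$. The measure $d\mu-d\hat\mu$ is nonnegative and concentrated on positive levels. Hence
\begin{equation}\label{eq:third}
 2\int_K(\beta+c)u\,dA\ge2\int_{[s_0,1)}k(\hat\mu(s+))\,s\,d\mu(s)\ge2\int_{[s_0,1)}k(\hat\mu(s+))\,s\,d\hat\mu(s).
\end{equation}
\end{step}

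\begin{step}[The sharp bound]
By Lemma~\ref{lem:functions}(ii), the first integrals on the right hand sides of \eqref{eq:first} and \eqref{eq:second} add up to $\int_{s_0}^1W(\hat\mu)\,ds$.

Now consider the sum of the last integral in \eqref{eq:second} and the right hand side of \eqref{eq:third}. Its absolutely continuous part is
\[
 \int_{s_0}^1s\,(1+k(\hat\mu))\hat\mu'\,ds=\int_{s_0}^1s\,(W\circ\hat\mu)'\,ds .
\]
A jump of $\hat\mu$ from $m_-$ to $m_+$ occurs at a level $s<0$. It contributes
\[
 2s\,k(m_+)(m_+-m_-)\ge s\int_{m_-}^{m_+}(1+k(m))\,dm=s\big(W(m_+)-W(m_-)\big),
\]
because $2k(m_+)\le1+k(m)$ for $m\le m_+$. The sum is therefore at least
\[
 \int_{[s_0,1)}s\,d(W\circ\hat\mu)=W(a_0)-\int_{s_0}^1W(\hat\mu)\,ds .
\]
The two integrals of $W(\hat\mu)$ cancel, and \eqref{eq:three} becomes
\[
 (1-c)\,\mathcal I(u)\ge W(a_0)-(1-c)(a_1-a_0)+\frac1{3\pi}\int_{s_0}^1D\,ds .
\]
We have $W(a_0)/(1-c)=H(a_0)$, and Lemma~\ref{lem:functions}(iii) gives $H(a_0)-(a_1-a_0)\ge H(a_1)$. Dividing by $1-c\in(0,1)$, we arrive at
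\begin{equation}\label{eq:final}
 \mathcal I(u)\ge H(\mu(1))+\frac1{3\pi}\int_{s_0}^1D\,ds .
\end{equation}
Since $\mu(1)\le a$ and $H$ is decreasing, this proves $\Lambda(K)\ge H(a)$.
\end{step}

\begin{step}[Strict inequality]
Suppose that $K$ is not a cap. Then there is $\gamma\in(0,a)$ such that every smooth open set $F\subset K$ with $|F|\ge a-\gamma$ has isoperimetric deficit at least $\gamma$. Otherwise there would be sets converging to $K$ in measure with deficit tending to zero. By lower semicontinuity of the perimeter, $K$ would then satisfy the isoperimetric inequality with equality.

Choose $\eta\in(0,1)$ with $(1-\eta)H(a-\gamma)>H(a)$. Given a generic $u$, choose a regular value $s_1\in(1-\eta,1-\eta/2)$. If $\mu(s_1)\ge a-\gamma$, then $D\ge\gamma$ almost everywhere on $(s_1,1)$, and \eqref{eq:final} gives
\[
 \mathcal I(u)\ge H(a)+\frac{\gamma\eta}{6\pi}.
\]
If $\mu(s_1)<a-\gamma$, we apply \eqref{eq:final} to the generic function $u/s_1$ and obtain
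\[
 \mathcal I(u)\ge s_1H(\mu(s_1))\ge(1-\eta)H(a-\gamma).
\]
Both lower bounds are independent of $u$ and larger than $H(a)$. Hence $\Lambda(K)>H(a)$.\qedhere
\end{step}
\end{proof}

\appendix

\section{Computations for spherical caps}\label{se:caps}

\begin{proof}[Proof of Lemma~\ref{lem:functions}]
Since $dm/dr=2\pi\sin r$, we have
\[
 V'=\frac{1-r\cot r}{2\pi r\sin r}=\frac1H,\qquad W'=1+r\cot r,\qquad-k'=\frac{r-\sin r\cos r}{2\pi\sin^3r}.
\]
Moreover,
\[
 r-\sin r\cos r=\int_0^r2\sin^2t\,dt\ge\int_0^r2\sin^2t\cos t\,dt=\tfrac23\sin^3r .
\]
This proves (i).

We have $2\pi-m=2\pi\cos r$ and $m(4\pi-m)=4\pi^2\sin^2r$. Thus the left hand side of (ii) equals
\[
 2\pi\Big(\cos r-\frac{r\cos^2r}{\sin r}\Big)+2\pi\Big(\frac r{\sin r}-\cos r\Big)=2\pi r\sin r .
\]

Finally,
\[
 \frac{H(m)+m}{2\pi}-1=\frac{r-\sin r\cos r}{\sin r-r\cos r}
 =\frac{\int_0^r\frac{2\sin t}t\;t\sin t\,dt}{\int_0^rt\sin t\,dt}.
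\]
The right hand side is the mean over $(0,r)$ of the strictly decreasing function $2\sin t/t$, with the positive weight $t\sin t$. It is therefore strictly decreasing in $r$, and it tends to $2$ as $r\to0$. This proves (iii).
\end{proof}

\end{document}
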